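\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\hPic}{\widehat{\operatorname{Pic}}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\dv}{div}
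\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Rea}{Re}

\title{Positivity of height pairing on some products of three curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the semidefinite form of Beilinson's Hodge index conjecture for every threefold over a number field that is rationally dominated by a product of three curves, two of which have Jacobians with complex multiplication.
The third curve is arbitrary, and the cycles need not be algebraically trivial.
Examples are the product of a CM abelian surface with any curve, and all the smooth hypersurfaces \(F(x_0,x_1)+x_2^d+x_3^d+x_4^d=0\).

The theorem follows from a case of the conjecture of Zhang on the pairing of the Gross--Schoen cycle with its image under three positive correspondences.
That pairing is an intersection number of three Poincar\'e bundles.
We determine its sign by a descent which repeatedly replaces a curve by the divisor of a small section on its square.
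\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The N\'eron--Tate height is a positive semidefinite quadratic form.
Faltings \cite{Fal} and Hriljac \cite{Hri} recognized this fact as the Hodge index theorem on an arithmetic surface.
Beilinson \cite{Bei} and Bloch \cite{Blo} extended the N\'eron--Tate pairing, conditionally in general, to a pairing \(\langle\ ,\ \rangle\) of homologically trivial cycles of any codimension.
Beilinson \cite[\S 5]{Bei}, and later Gillet and Soul\'e \cite{GiS}, conjectured that the index theorem persists.
The first new case is that of a threefold \(X\) with an ample class \(L\).
There the conjecture says that \(\langle z,z\rangle>0\) for every nonzero \(z\in \CH^2_{\hom}(X)\) with \(Lz=0\).

Over a function field of characteristic zero, the inequality \(\langle z,z\rangle\geqq 0\) follows from Hodge theory on the total space \cite{ZhaFun}.
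No such argument is available over a number field.
There the conjecture is known for divisors, see \cite{Mor}, and K\"unnemann \cite{KunPic} related the case of algebraically trivial cycles to N\'eron--Tate heights on higher Picard varieties.
For the Gross--Schoen cycle \cite{GrS}, Gao and Zhang \cite{GZ} proved a lower bound \(\epsilon h_{\mathrm{Fal}}-c\) on a dense open subset of the moduli of curves.
This gives the expected sign for the curves in that subset whose Faltings height is large.

We determine the sign of all the primitive cycles on a class of threefolds which has moduli, and whose third cohomology is in general not that of a curve.
We do not treat the other half of the conjecture, namely that a primitive cycle of height zero vanishes.

\subsection*{Overview of the main results}

Chow groups have rational coefficients, and CM stands for complex multiplication over \(\ol\bQ\).

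\begin{thm}\label{thm:threefold}
Let \(X\) be a smooth projective threefold over \(\ol\bQ\).
Suppose that there is a dominant rational map \(C_1\times C_2\times C_3\dashrightarrow X\), where the \(C_j\) are curves and the Jacobians of \(C_1\) and \(C_2\) have CM.
Let \(L\) be an ample class on \(X\).
Then \(\langle z,z\rangle\geqq 0\) for every \(z\in \CH^2_{\hom}(X)\) such that \(Lz=0\).
\end{thm}

The pairing is unconditionally defined on these threefolds, as we recall in \S\ref{sec:Review}.
Nothing is assumed about the endomorphisms or the reduction of \(C_3\).
The theorem covers \(S\times C\), where \(C\) is any curve and \(S\) is a CM abelian surface, its Kummer surface or a Fermat surface.
It also covers a two-dimensional family of quintic threefolds.
See Example \ref{ex:threefolds}.

We deduce Theorem \ref{thm:threefold} from a statement about one curve.
Let \(C\) be a curve of genus at least \(2\) over \(\ol\bQ\) with Jacobian \(J\).
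Let \(\Delta_e\in\CH^2_{\hom}(C^3)\) be the Gross--Schoen cycle attached to a divisor \(e\) of degree \(1\).
We view \(t\in\End(J)_\bQ\) as a correspondence on \(C\) that is trivial on \(e\times C\) and \(C\times e\).
We call \(t\) positive if it is symmetric and positive semidefinite for the Rosati involution.
Zhang \cite[\S 2.4]{ZhaGS} conjectured the following inequality for any three positive correspondences.

\begin{thm}\label{thm:GS}
Let \(t_1,t_2,t_3\in\End(J)_\bQ\) be positive.
Suppose that the images of \(t_1\) and \(t_2\) have CM.
Then
\[
    \langle\Delta_e,(t_1\otimes t_2\otimes t_3)^*\Delta_e\rangle\geqq 0.
\]
\end{thm}

\subsection*{The formula by Zhang}

Zhang \cite[Theorem 2.3.5]{ZhaGS} showed that the pairing in Theorem \ref{thm:GS} is the intersection number on \(C\times C\) of three pull-backs of the Poincar\'e bundle with its canonical metric.
Gu \cite{Gu} recently extended this formula to cycles of any dimension on abelian varieties, and conjectured the sign of the resulting number.
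These formulas do not reveal the sign, because the Poincar\'e bundle is neither nef nor anti-nef.
They do turn the question into one about line bundles.
Our main result in that form is Theorem \ref{thm:sign}.
Its proof uses the Hodge index theorem only on curves.
The other global input is the arithmetic Hilbert--Samuel formula, applied as in Zhang's theorem on successive minima \cite{ZhaSmall}.

\subsection*{Descent on the square of a curve}

Here is the idea in the simplest case.
Take a curve with maps \(x_1,x_2\) to elliptic curves with CM by \(\bQ(i)\), and a map \(x_3\) to any abelian variety.
Let \(\tau\) be the height whose sign we want.
Let \(a_3\) be the degree of \(x_3\) times the canonical height of the image of the curve by \((x_1,x_2)\).
Define \(a_1,a_2\) by permuting the indices.
These three numbers are nonnegative.

On the square of the curve, consider the maps \(x_c-x_c'\) and \(x_c+ix_c'\).
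We allow complex linear combinations of maps, so this makes sense also for \(c=3\).
Pull back the three polarizations by the first set of maps and add them with weights \(1,1,w\), where \(w\) is small.
Take the divisor of a small section of a multiple of this bundle, and equip it with the second set of maps.
After a normalization and an average over some twists, \(\tau\) is unchanged, while \(a_3\) becomes at most
\[
    a_3+w\tau/2+O(w^2).
\]
If \(\tau\) were negative, then we could lower \(a_3\) again and again.
The constant in \(O(w^2)\) involves \(a_1\) and \(a_2\), and these grow during the process.
However, they can be made to grow only linearly in the number of steps.
The gains then add up like the harmonic series, which contradicts \(a_3\geqq 0\).

The third map enters only through the perturbation of size \(w\), and this is why it can be arbitrary.
For the first two maps we need an exact identity, Lemma \ref{lem:alt}.
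We do not know how to replace it without CM.

\subsection*{Organization of this paper}

Part \ref{part:Prep} collects what we need about adelic line bundles and sets up a calculus for complex linear combinations of maps to abelian varieties.
Part \ref{part:Sign} proves Theorem \ref{thm:sign}.
We state it in \S\ref{sec:Marked}, cut curves out of surfaces in \S\ref{sec:Constr}, calculate their invariants in \S\ref{sec:Calc} and run the descent in \S\ref{sec:Descent}.
Part \ref{part:BB} translates the result into Theorems \ref{thm:GS} and \ref{thm:threefold}.

\part{Arakelov-theoretic preparations}\label{part:Prep}

The facts quoted in \S\ref{sec:Adelic} are standard.
The two rules of calculation that we use later are Lemmas \ref{lem:alt} and \ref{lem:contract}.

\section{General notations}\label{sec:Not}

Varieties are integral and projective over \(\ol\bQ\), and curves are smooth unless they are given as subvarieties.
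A subscript \(\bQ\), \(\bR\) or \(\bC\) on an abelian group means the extension of scalars.
A bar means the complex conjugation of these scalars, and \(i=\sqrt{-1}\).
An abelian variety has CM if \(\End(A)_\bQ\) is a field of degree \(2\dim A\) for each of its simple factors \(A\).
For a variety \(V\) and an abelian variety \(A\), let \(\Mor(V,A)\) be the group of all the morphisms \(V\to A\).
We omit the notation for pull-backs by projections.

\section{Recollections on adelic line bundles}\label{sec:Adelic}

Let \(\hPic(V)\) be the \(\bQ\)-vector space of the classes of integrable adelic line bundles \cite{ZhaSmall} on \(V\), defined over variable number fields \(K\).
Put \(n=\dim V\).
For classes \(M_j\), the symbol \(M_1\cdots M_k\cdot V\) means the geometric intersection number if \(k=n\).
If \(k=n+1\), it means the arithmetic intersection number divided by \([K:\bQ]\).
Both satisfy the projection formula and are nonnegative on nef classes.
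We extend them multilinearly to \(\hPic(V)_\bC\).
Put \(n_v=[K_v:\bQ_v]/[K:\bQ]\) for a place \(v\) of \(K\).
We use the following results.

\begin{enumerate}
\item[(A1)] For a nonzero section \(s\) of \(M_0\), we have \cite{CLT}
\[
    M_1\cdots M_n\cdot\dv(s)=M_0\cdots M_n\cdot V+\sum_v n_v\int\log\|s\|_v\,d\mu_v.
\]
The measure \(\mu_v=c_1(M_1)_v\cdots c_1(M_n)_v\) is multilinear in the \(M_j\).
Its total mass is \(M_1\cdots M_n\cdot V\), and it is positive if these classes are nef.

\item[(A2)] Let \(V\) be a surface, and let \(L\) be a nef class whose underlying bundle is ample.
If \(e<(L^3\cdot V)/(3L^2\cdot V)\), then some positive multiple \(NL\) has a nonzero section \(s\) with \(\sum_v n_v\log\sup\|s\|_v\leqq -Ne\).
This is the arithmetic Hilbert--Samuel formula combined with Minkowski's theorem \cite[\S 1]{ZhaSmall}.

\item[(A3)] If \(M\) is a real class of degree \(0\) on a curve \(C\), then \(M^2\cdot C\leqq 0\) \cite{Fal,Hri,YZ}.

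\item[(A4)] Let \(C\) be a curve and \(Y\) a smooth variety.
The Deligne pairing of \(M,N\in\hPic(C\times Y)\), which we write \(\int_C MN\in\hPic(Y)\), is symmetric and bilinear, and commutes with base change.
It satisfies
\[
    MNH_1\cdots H_k\cdot(C\times Y)=\Bigl(\int_C MN\Bigr)H_1\cdots H_k\cdot Y
\]
for \(H_j\in\hPic(Y)\) and \(k\in\{\dim Y-1,\dim Y\}\).
If \(N\) comes from \(Y\), then \(\int_C MN\) is \(N\) times the degree of \(M\) on the fibers.
See \cite[\S 1.1]{ZhaSemi} and \cite[\S 3]{dJ}.

\item[(A5)] On an abelian variety, a class \(M\) with \([2]^*M=kM\) for a given \(k>1\) is determined by its underlying \(\bQ\)-line bundle.
Every symmetric \(\bQ\)-line bundle has such a lift with \(k=4\).
This canonical lift satisfies the theorem of the cube, and it is nef if the bundle is ample \cite[\S 2]{ZhaSmall}.
\end{enumerate}

By a polarization, we mean the canonical lift of an ample symmetric \(\bQ\)-line bundle.

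\begin{defi}
A class in \(\hPic(V)\) is \emph{positive} if it is the pull-back of a polarization by a morphism to an abelian variety.
A class in \(\hPic(V)_\bR\) is \emph{positive} if it is a limit of such classes inside a finite-dimensional subspace.
A \emph{canonical class} is a \(\bC\)-linear combination of positive classes.
For two quadratic expressions in canonical classes, \(\equiv\) means that they have the same geometric and arithmetic intersection numbers with all canonical classes.
\end{defi}

The positive classes form a convex cone.
By continuity, their intersection numbers are nonnegative and their measures in (A1) are positive.

\begin{lem}\label{lem:square}
Let \(M\) be a positive real class on an abelian variety \(A\).
Suppose that \([2]^*M=4M\) and that \(c_1(M)^2=0\) in cohomology.
Then \((f^*M)^2\equiv 0\) for every morphism \(f\colon V\to A\).
\end{lem}

\begin{proof}
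The geometric numbers clearly vanish.
It remains to intersect \((f^*M)^2\) with \(n-1\) pull-backs of polarizations on abelian varieties \(G_1,\dots,G_{n-1}\), where \(n=\dim V\).
Put \(G=A\times\prod G_j\).
Let \(\theta\) be the sum of these polarizations and of one on \(A\).
By positivity and the projection formula, it suffices to show that \(M^2\theta^{k-1}\cdot Y=0\) for every subvariety \(Y\subseteq G\) of dimension \(k\geqq 1\).

We use descending induction on \(k\).
If \(Y=G\), then \([2]^*\) multiplies the number both by \(4^{k+1}\) and by \(\deg[2]=4^k\), so it vanishes.
Otherwise, take a subvariety \(Y'\supset Y\) of dimension \(k+1\) and a nonzero section \(s\) of a multiple of \(\theta\) on \(Y'\) that vanishes on \(Y\).
The measures \(c_1(M)_v^2c_1(\theta)_v^{k-1}\) on \(Y'\) are positive and have mass \(0\), so they vanish.
Thus \(M^2\theta^{k-1}\cdot\dv(s)=0\) by (A1) and the induction hypothesis.
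Each component of \(\dv(s)\) contributes a nonnegative number, and \(Y\) is one of them.
\end{proof}

\section{Settings}\label{sec:Set}

Let \((A,\theta)\) be a polarized abelian variety.
For \(x,y\in\Mor(V,A)\), put
\[
    (x,y)=\tfrac12\bigl((x+y)^*\theta-x^*\theta-y^*\theta\bigr).
\]
By (A5), this is symmetric and biadditive, \((x,x)=x^*\theta\), and \((\phi x,y)=(x,\phi^\dagger y)\) for the Rosati involution \(\dagger\).
Extend it bilinearly to \(\Mor(V,A)_\bC\), and put
\[
    P(x,y)=(x,\ol y),\qquad \ell(x)=P(x,x).
\]
Thus \(P\) is a Hermitian form with values in the canonical classes, linear in the first variable.
The class \(\ell(x)\) is positive, as one sees by taking the real and imaginary parts of \(x\).

The algebra \(\End(A)_\bC\) with the involution \(\phi\mapsto\ol\phi{}^\dagger\) is a finite-dimensional \(C^*\)-algebra.
A \emph{minimal projector} is a self-adjoint idempotent \(p\neq 0\) with \(p\End(A)_\bC\,p=\bC p\).
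The identity is a sum of mutually orthogonal minimal projectors \(p\), and then \(P(x,y)=\sum_p P(px,py)\).
If \(A\) is simple and has CM, then \(\End(A)_\bC\) is commutative, each minimal projector \(p\) has rank one on \(H^1(A,\bC)\), and \(p\ol p=0\).

Until the end of Part \ref{part:Sign}, we fix simple polarized abelian varieties \(A_1,A_2,A_3\) and minimal projectors \(p_c\in\End(A_c)_\bC\).
We assume that \(A_1\) and \(A_2\) have CM.
We also assume that any two of the \(A_c\) are either equal as polarized abelian varieties or not isogenous.
Put
\[
    \cM_c(V)=p_c\Mor(V,A_c)_\bC.
\]
We say that two indices \(b\neq c\) are \emph{conjugate} if \(A_b=A_c\) and \(p_c=\ol p_b\).
At least one of \(A_b,A_c\) has CM.
Hence \(p_c\Hom(A_b,A_c)_\bC\,\ol p_b=0\) unless \(b,c\) are conjugate.

\begin{lem}\label{lem:alt}
Let \(c\in\{1,2\}\).
For \(x,x',y,y'\in\cM_c(V)\), we have
\[
    P(x,y)P(x',y')\equiv -P(x',y)P(x,y').
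\]
In particular, for \(\alpha,\beta,\gamma,\delta\in\bC\),
\begin{align}
    \ell(\alpha x+\beta x')\,\ell(\gamma x+\delta x')&\equiv|\alpha\delta-\beta\gamma|^2\,\ell(x)\ell(x'), \label{det}\\
    \ell(x-x')\,P(x,y)&\equiv\ell(x')P(x,y)+\ell(x)P(x',y). \label{split}
\end{align}
\end{lem}

\begin{proof}
Since \(p_c\) has rank one, the cohomology class of \(\ell(p_c\,\id_{A_c})\) is a multiple of \(\xi\wedge\ol\xi\) for some \(\xi\in H^1(A_c,\bC)\).
By Lemma \ref{lem:square}, \(\ell(p_cf)^2\equiv 0\) for \(f\in\Mor(V,A_c)\).
The same holds for \(f\in\Mor(V,A_c)_\bR\) by homogeneity and continuity.
Every \(x\in\cM_c(V)\) equals \(p_c(x+\ol x)\), so \(\ell(x)^2\equiv 0\).
Polarizing this identity gives the first assertion.
It says that \(P(x,y)P(x',y')\) is alternating in \((x,x')\) and in \((y,y')\), from which \eqref{det} and \eqref{split} follow.
\end{proof}

\begin{lem}\label{lem:contract}
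Let \(C\) be a curve, \(Y\) a smooth variety, and \(x\in\cM_b(C)\).
\begin{enumerate}
\item For \(u\in\cM_b(Y)\), the class \(P(x,u)\) has degree \(0\) on the fibers of \(C\times Y\to Y\).
\item Suppose that \(b\neq c\) are not conjugate.
Then \(\int_C P(x,u)P(y,v)=0\) for all \(y\in\cM_c(C)\), \(u\in\cM_b(Y)\) and \(v\in\cM_c(Y)\).
\item Suppose that \(\ell(x)\cdot C=1\).
There is a real number \(\kappa\geqq 0\), depending only on \(x\), such that
\[
    \int_C P(u,x)P(x,v)=-\kappa P(u,v)\qquad(u,v\in\cM_b(Y)).
\]
If \(b\in\{1,2\}\), then \(\kappa=1\).
\item For \(N\in\hPic(C)_\bC\), there is \(t\in A_b(\ol\bQ)_\bC\), depending only on \(x\) and \(N\), such that \(\int_C N\,P(x,u)=P(t,u)\) for \(u\in\Mor(Y,A_b)_\bC\).
\end{enumerate}
\end{lem}

\begin{proof}
The restriction of the Poincar\'e bundle to a fiber is algebraically trivial, which gives (1).

Let \(f\colon C\to A_b\) and \(g\colon C\to A_c\) be morphisms, where \(b=c\) is allowed.
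Put \(Q=\int_C(f,\pr_1)(g,\pr_2)\in\hPic(A_b\times A_c)\).
By base change, \(([m]\times[n])^*Q=mnQ\) for all integers \(m,n\).
So the bundle underlying \(Q\) is a divisorial correspondence.
It thus underlies \((\gamma\,\pr_1,\pr_2)\) for some \(\gamma\in\Hom(A_b,A_c)_\bQ\), and \(Q=(\gamma\,\pr_1,\pr_2)\) by (A5).
By base change and linearity, for complex \(f,g\) there is \(\gamma\in\Hom(A_b,A_c)_\bC\) such that
\[
    \int_C(f,u)(g,v)=(\gamma u,v)
\]
for all complex \(u,v\).

The integral in (2) is therefore of the form \(P(p_c\gamma\ol p_b\ol u,v)\), which is zero.
The integral in (3) is of the form \(P(p_b\gamma p_bu,v)=-\kappa P(u,v)\) with \(\kappa\in\bC\).
To find \(\kappa\), take \(Y=C\) and let \(u=v=x'\) be the copy of \(x\) on \(Y\).
We get
\[
    \kappa=-P(x',x)P(x,x')\cdot(C\times C).
\]
The real and imaginary parts of \(P(x,x')\) have degree \(0\) on both rulings.
Hence \(\kappa\geqq 0\) by the geometric Hodge index theorem on \(C\times C\).
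If \(b\in\{1,2\}\), then Lemma \ref{lem:alt} gives \(\kappa=\ell(x)\ell(x')\cdot(C\times C)=1\).

For (4), by linearity it suffices to treat a morphism \(f\) and a class \(N\) lying over a divisor \(\sum n_jq_j\).
Put \(t=\sum n_jf(q_j)\).
The classes \(\int_C N\,(f,\id)\) and \((t,\id)\) on \(A_b\) have the same underlying bundle, and \([2]^*\) doubles both.
They are equal by (A5).
\end{proof}

\part{The sign of a triple intersection number}\label{part:Sign}

This part is independent of the Beilinson--Bloch pairing.
We introduce two operations on curves with three maps.
The first, Proposition \ref{prop:merge}, merges two curves into an irreducible one.
The second, Proposition \ref{prop:lower}, lowers a height if Theorem \ref{thm:sign} fails.
The second operation needs an irreducible curve and may return a reducible one, so the descent uses both.

\section{Marked curves}\label{sec:Marked}

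\begin{defi}
A \emph{marked curve} is a tuple \(\Gamma=(C,m,x_1,x_2,x_3)\) of a curve \(C\), a real weight \(m>0\) and elements \(x_c\in\cM_c(C)\).
Put
\[
    d_c(\Gamma)=m\,\ell(x_c)\cdot C,\qquad h_{bc}(\Gamma)=m\,\ell(x_b)\ell(x_c)\cdot C.
\]
For two marked curves, put
\[
    \tau(\Gamma,\Gamma')=-mm'\,P(x_1,x_1')P(x_2,x_2')P(x_3,x_3')\cdot(C\times C').
\]
\end{defi}

The degrees \(d_c\) and the heights \(h_{bc}\) are nonnegative.
Extend \(\tau\) to a Hermitian form on the complex vector space with the marked curves as a basis.
Let \(\cH\) be the quotient by its radical, and let \(z(\Gamma)\in\cH\) be the class of \(\Gamma\).
Convergence in \(\cH\) always means convergence inside a finite-dimensional subspace, so \(\tau\) respects limits.

\begin{thm}\label{thm:sign}
The form \(\tau\) is positive semidefinite.
\end{thm}

A \emph{configuration} \(Z\) is a finite formal sum of marked curves.
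Define \(z(Z)\), \(d_c(Z)\) and \(h_{bc}(Z)\) by additivity.
Put
\[
    \tau(Z)=\tau(z(Z),z(Z)),\qquad a_1=d_1h_{23},\qquad a_2=d_2h_{13},\qquad a_3=d_3h_{12}.
\]
For \(\lambda>0\) and \(s_c\in\bC^\times\), the \emph{rescaling} by \((\lambda;s_1,s_2,s_3)\) replaces \(m\) by \(\lambda m\) and \(x_c\) by \(s_cx_c\).
It acts by
\begin{align}\label{scale}
    z\mapsto\lambda s_1s_2s_3\,z,\qquad d_c\mapsto\lambda|s_c|^2d_c,\qquad h_{bc}\mapsto\lambda|s_bs_c|^2h_{bc}.
\end{align}
So it multiplies \(\tau(Z),a_1,a_2,a_3\) by one and the same number.
By \eqref{scale}, every element of \(\cH\) is the class of a configuration.
Therefore, Theorem \ref{thm:sign} says that there is no configuration with \(\tau(Z)=-1\).

One case reduces to the N\'eron--Tate height.

\begin{lem}\label{lem:conj}
Theorem \ref{thm:sign} holds if two of the indices are conjugate.
\end{lem}

\begin{proof}
Let \(a\in\{1,2\}\) and \(b\) be conjugate, and let \(c\) be the third index.
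For a marked curve \(\Gamma\), put \(u=\ol x_b\in\cM_a(C)\) and \(N=P(x_a,u)\).
By Lemma \ref{lem:alt},
\[
    P(x_a,x_a')P(x_b,x_b')=P(x_a,x_a')P(u',u)\equiv -N\ol{N'}.
\]
Let \(t\) be attached to \(x_c\) and \(mN\) by Lemma \ref{lem:contract} (4), and define \(t'\) likewise.
Integrating over \(C\) and then over \(C'\) shows that \(\tau(\Gamma,\Gamma')\) is the arithmetic degree of \(P(t,t')\).
This is the Hermitian extension of the N\'eron--Tate form, which is semidefinite.
\end{proof}

In the rest of this part, we assume that no two indices are conjugate.

\section{Construction of curves in a surface}\label{sec:Constr}

\begin{lem}\label{lem:cut}
Let \(V\) be a product of two curves of positive genus.
Take \(X_c\in\cM_c(V)\) for \(c=1,2,3\) and a positive real class \(L\) on \(V\).
There is a unique \(z_L\in\cH\) such that
\begin{align}\label{zL}
    \tau(z_L,z(\Gamma''))=-m''\,L\,P(X_1,v_1)P(X_2,v_2)P(X_3,v_3)\cdot(V\times C'')
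\end{align}
for every marked curve \(\Gamma''=(C'',m'',v_1,v_2,v_3)\).
Moreover, in each of the two cases below, there is a sequence \(Z_k\) of configurations such that
\begin{gather*}
    z(Z_k)\to z_L,\qquad d_c(Z_k)\to L\,\ell(X_c)\cdot V,\\
    \limsup h_{bc}(Z_k)\leqq L\,\ell(X_b)\ell(X_c)\cdot V-e\,\ell(X_b)\ell(X_c)\cdot V.
\end{gather*}
\begin{enumerate}
\item We take \(e=0\), and require each \(Z_k\) to be a single marked curve.
\item We assume \(L^2\cdot V>0\), and take \(e=(L^3\cdot V)/(3L^2\cdot V)\).
\end{enumerate}
\end{lem}

\begin{proof}
The surface \(V\) has a finite map to an abelian variety.
So \(L\) is the limit, in a finite-dimensional space, of rational positive classes \(L_k\) with ample underlying bundles.
We first find nonzero sections \(s_k\) of positive multiples \(N_kL_k\) such that
\[
    \sum_v n_v\log\sup\|s_k\|_v\leqq -N_ke_k,\qquad e_k\to e.
\]
In the case (2), this is (A2).
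In the case (1), write a multiple of \(L_k\) as \(f^*\theta\), where \(f\) is finite and \(\theta\) is very ample.
Take a basis \(\sigma_j\) of the sections of \(\theta\).
For roots of unity \(\zeta_j\) and \(n\geqq 1\), consider the section \(([n]\circ f)^*\sum\zeta_j\sigma_j\) of \(n^2f^*\theta\).
The sum of its logarithmic sup norms is bounded above independently of \(n\) and the \(\zeta_j\).
The tuples of roots of unity are Zariski dense, so by Bertini's theorem we can make its divisor integral.
We then take \(n\) large.

Let \(Z_k\) consist of the normalized components of \(\dv(s_k)/N_k\), weighted by their multiplicities and marked by the \(X_c\).
The assertion on \(d_c\) is clear, and that on \(h_{bc}\) follows from (A1).

We claim that the measures \(\mu_v\) on \(V\times C''\) attached to the three classes \(P(X_c,v_c)\) vanish.
We use a scaling argument, a variant of which appears in \cite[\S 3]{Gu}.
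For \(t>0\), we have
\[
    tP(X_c,v_c)=\frac14\sum_{j=0}^3 i^j\,\ell(X_c+i^jtv_c).
\]
So the total variation of \(t^3\mu_v\) is bounded by a sum of geometric intersection numbers of the positive classes on the right.
These are polynomials in \(t\) of degree at most \(2\), because the coefficient of \(t^r\) has K\"unneth degree \(r\) along \(C''\).
Letting \(t\to\infty\) proves the claim.

By the claim and (A1), the equality \eqref{zL} holds for \(z(Z_k)\) and \(L_k\).
Its right side is linear in \(L\), and \(\tau\) is nondegenerate on \(\cH\).
Hence \(L_k\mapsto z(Z_k)\) extends to a real linear map on the span of the \(L_k\).
This span is finite-dimensional and contains \(L\).
The value at \(L\) is the required \(z_L\), and \(z(Z_k)\to z_L\).
\end{proof}

We apply the lemma to \(V=C\times C'\) for two marked curves \(\Gamma,\Gamma'\) with \(d_1,d_1'>0\).
From now on, every intersection number on \(V\) or \(V\times C''\) is multiplied by the weights of the factors, and we drop ``\({}\cdot V\)'' from the notation.
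The weights of the \(Z_k\) are multiplied by \(mm'\) accordingly.
Put
\[
    \ell_c=\ell(x_c),\qquad\ell_c'=\ell(x_c'),\qquad P_c=P(x_c,x_c'),\qquad y_c=x_c-x_c'.
\]
Then \(\ell(y_c)=\ell_c+\ell_c'-P_c-\ol P_c\).
By (A4), we have \(\ell_b\ell_c'=d_bd_c'\) and \(\ell_a\ell_b\ell_c'=h_{ab}d_c'\), and products of classes coming from only one factor vanish.

Most of the other terms are removed by an average.
Fix a sign \(\sigma\).
A \emph{twist of sign \(\sigma\)} is a rescaling of \(\Gamma'\) by one of the \(14\) tuples
\[
    \Bigl(1;\ \zeta,\ \epsilon i\zeta,\ \frac{\sigma}{\epsilon i\zeta^2}\Bigr),\qquad\zeta^7=1,\quad\epsilon=\pm1.
\]
It multiplies \(z(\Gamma')\) by \(\sigma\) and preserves \(d_c'\) and \(h_{bc}'\).
We write \(\Av\) for the average over these twists.
The \emph{charge} of a monomial in the classes \(P(\cdot,\cdot)\) is \((n_1,n_2,n_3)\), where \(n_c\) is the number of the occurrences of \(x_c'\) as a first variable minus the number of those as a second variable.

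\begin{lem}\label{lem:charge}
Suppose that \(|n_1-n_2|\leqq 3\) and \(|n_1+n_2-2n_3|\leqq 6\).
Then a monomial of charge \((n_1,n_2,n_3)\) has average \(0\) unless \(n_1=n_2=n_3\).
\end{lem}

\begin{proof}
A twist multiplies the monomial by \(\zeta^{n_1+n_2-2n_3}(\epsilon i)^{n_2-n_3}\sigma^{n_3}\).
If the average of this factor is nonzero, then \(n_1+n_2=2n_3\) and \(n_2-n_3\) is even.
So \(n_1-n_2=-2(n_2-n_3)\) is divisible by \(4\), hence zero.
\end{proof}

The hypothesis holds for all the monomials below.
Indeed, either \(\sum|n_c|\leqq 3\), or the charge differs from an element of \(\{0,1\}^3\) by at most \(1\) in one coordinate.

\section{Calculation of the two operations}\label{sec:Calc}

\begin{prop}\label{prop:merge}
Let \(\Gamma,\Gamma'\) be marked curves with \(d_1=d_1'=1\).
Put \(d_c^+=d_c+d_c'\) and \(h_{1c}^+=h_{1c}+h_{1c}'\) for \(c=2,3\), and
\[
    h_{23}^+=h_{23}+h_{23}'+d_2h_{13}'+d_2'h_{13}+d_3h_{12}'+d_3'h_{12}+2\Rea\tau(\Gamma,\Gamma').
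\]
Let \(\Psi\) be a linear form in \((d_2,d_3,h_{12},h_{13},h_{23})\) with nonnegative coefficients.
Then there are marked curves \(\Gamma_k\) with \(d_1(\Gamma_k)=1\) such that
\[
    z(\Gamma_k)\to z(\Gamma)+z(\Gamma'),\qquad\limsup\Psi(\Gamma_k)\leqq\Psi(d_2^+,d_3^+,h_{12}^+,h_{13}^+,h_{23}^+).
\]
\end{prop}

\begin{proof}
Twist \(\Gamma'\) with sign \(+1\), and put
\[
    L=\ell(y_1),\qquad X_1=x_1,\qquad X_2=x_2+x_2',\qquad X_3=x_3+x_3'.
\]
We first show that \(z_L=z(\Gamma)+z(\Gamma')\) for every twist.
By \eqref{split}, the product in \eqref{zL} is the sum of
\[
    \ell_1'\,P(x_1,v_1)P(x_2+x_2',v_2)P(x_3+x_3',v_3)
\]
and of the same expression with the two curves exchanged.
Expand the displayed one and integrate over \(C\).
The term with \(x_2',x_3'\) vanishes by Lemma \ref{lem:contract} (1).
The two mixed terms vanish by Lemma \ref{lem:contract} (2).
The term with \(x_2,x_3\) contributes \(d_1'z(\Gamma)=z(\Gamma)\).
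Similarly, the other expression contributes \(z(\Gamma')\).

By \eqref{det}, we have \(L\,\ell(X_1)\equiv\ell_1\ell_1'\).
Hence \(L\,\ell(X_1)=1\) for every twist.
Lemma \ref{lem:charge} gives, for \(c=2,3\),
\begin{gather*}
    \Av L\,\ell(X_c)=(\ell_1+\ell_1')(\ell_c+\ell_c')=d_c^+,\qquad
    \Av L\,\ell(X_1)\ell(X_c)=\ell_1\ell_1'(\ell_c+\ell_c')=h_{1c}^+,\\
    \Av L\,\ell(X_2)\ell(X_3)=\prod_{b=1}^3(\ell_b+\ell_b')-2\Rea P_1P_2P_3=h_{23}^+.
\end{gather*}
Choose a twist for which \(\Psi\) of these five intersection numbers is at most its average.
Apply Lemma \ref{lem:cut} (1) to it.
The resulting curves have \(d_1\to 1\), and we rescale their first markings to get \(d_1=1\).
\end{proof}

\begin{prop}\label{prop:lower}
Let \(\Gamma\) be a marked curve with \(\tau(\Gamma)=-1\) and \(a_1\leqq a_2+a_3\).
Put \(R=a_2+a_3+1\).
Then there is a configuration \(Z\) such that
\[
    \tau(Z)=-1,\qquad a_3(Z)\leqq a_3-\frac1{100R},\qquad a_2(Z)\leqq R.
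\]
\end{prop}

\begin{proof}
We first note that
\begin{align}\label{const}
    d_c(\Gamma)=0\ \Longrightarrow\ z(\Gamma)=0
\end{align}
for any marked curve and any \(c\).
Indeed, the degree of \(\ell\) is positive definite on \(\Mor(C,A_c)_\bC\) modulo the constant maps.
So \(x_c\) is constant, and Lemma \ref{lem:contract} (2) applies to the other two factors in \(\tau(\Gamma,\Gamma')\).

Thus our \(\Gamma\) has \(d_1d_2d_3>0\).
By \eqref{scale}, we may assume that \(d_1=d_2=d_3=1\) without changing \(z=z(\Gamma)\).
Then \((h_{23},h_{13},h_{12})=(a_1,a_2,a_3)\).
Put \(H=a_1+a_2+a_3\), so that \(H+1\leqq 2R\).
Let \(\Gamma'\) be a twist of \(\Gamma\) of sign \(-1\).
Then \(z(\Gamma')=-z\), and \(P_1P_2P_3=-\tau(z,-z)=-1\).
Put
\[
    w=\frac1{20R},\qquad L=\ell(y_1)+\ell(y_2)+w\,\ell(y_3),\qquad X_c=x_c+ix_c'.
\]
We have \(\ell(X_c)=\ell_c+\ell_c'-iP_c+i\ol P_c\).
By the parallelogram law, both \(\ell(X_c)\) and \(\ell(y_c)\) can be bounded by \(2(\ell_c+\ell_c')\) inside intersection numbers of positive classes.

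\smallskip
\emph{The degrees.}
The coefficient of \(P_c\ol P_c\) in \(\ell(y_c)\ell(X_c)\) is \(-i+i=0\).
So Lemma \ref{lem:charge} gives \(\Av\ell(y_b)\ell(X_c)=2\) for all \(b,c\).
Hence
\begin{align}\label{newd}
    \Av L\,\ell(X_c)=2(2+w).
\end{align}

\smallskip
\emph{The class in \(\cH\).}
Let \(\kappa_c\) be the constant of Lemma \ref{lem:contract} (3) for \(\sqrt m\,x_c\).
It is also the constant for \(\sqrt m\,x_c'\).
Expand \(\ell(y_c)\prod_bP(x_b+ix_b',v_b)\).
The monomials of charge \((0,0,0)\) and \((1,1,1)\), and their contributions to \(z_{\ell(y_c)}\), are as follows:
\begin{align*}
    (\ell_c+\ell_c')\prod_bP(x_b,v_b)&\quad\text{gives}\quad z,\\
    -i\,P(x_c,x_c')P(x_c',v_c)\prod_{b\neq c}P(x_b,v_b)&\quad\text{gives}\quad i\kappa_cz,\\
    i^3(\ell_c+\ell_c')\prod_bP(x_b',v_b)&\quad\text{gives}\quad i^3z(\Gamma')=iz,\\
    -i^2P(x_c',x_c)P(x_c,v_c)\prod_{b\neq c}P(x_b',v_b)&\quad\text{gives}\quad i^2\kappa_cz(\Gamma')=\kappa_cz.
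\end{align*}
We integrated over \(C'\) in the second line and over \(C\) in the fourth.
The sum is \((1+i)(1+\kappa_c)z\).
Since \(\kappa_1=\kappa_2=1\), we obtain
\begin{align}\label{newz}
    \Av z_L=(1+i)(4+w+w\kappa_3)\,z,\qquad\kappa_3\geqq 0.
\end{align}

\smallskip
\emph{The gain from the small section.}
We claim that
\begin{align}\label{two}
    \ell(y_1)\ell(y_2)=\ell(X_1)\ell(X_2)=2
\end{align}
for each twist, and not only on average.
By Lemma \ref{lem:contract} (1) and (2), both numbers equal \(2+2\Rea P_1\ol P_2\).
Before the twist, \(P_1\ol P_2\) is real, because exchanging the two factors of \(C\times C\) conjugates it.
The twist multiplies it by \(\epsilon i\).
This proves \eqref{two}.

We have \(\ell(y_1)^2=\ell(y_2)^2=0\) and \(\ell(y_3)\ell(y_c)\leqq 8\) for all \(c\).
Hence \(4\leqq L^2\leqq 4+40w\).
Also \(L^3\geqq 6w\,\ell(y_1)\ell(y_2)\ell(y_3)\) by positivity.
Therefore, \(e=L^3/(3L^2)\) is nonnegative and satisfies
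\[
    2e\geqq w(1-10w)\,\ell(y_1)\ell(y_2)\ell(y_3).
\]
By Lemma \ref{lem:charge}, the last triple product has average \(2H-2\Rea P_1P_2P_3=2H+2\).
So
\begin{align}\label{gain}
    \Av 2e\geqq w(1-10w)(2H+2).
\end{align}

\smallskip
\emph{The heights.}
If \(\{a,b,c\}=\{1,2,3\}\), then the coefficient of \(P_1P_2P_3\) in \(\ell(y_a)\ell(X_b)\ell(X_c)\) is \(-(-i)^2=1\).
This is the opposite of its coefficient in \(\ell(y_1)\ell(y_2)\ell(y_3)\).
Thus
\begin{align}\label{mixed}
    \Av\ell(y_a)\ell(X_b)\ell(X_c)=2H+2\Rea P_1P_2P_3=2H-2.
\end{align}
If \(b\in\{1,2\}\) and \(c\neq b\), then \eqref{det} gives
\begin{align}\label{pure}
    \Av\ell(y_b)\ell(X_b)\ell(X_c)=2\,\ell_b\ell_b'(\ell_c+\ell_c')=4h_{bc}.
\end{align}
By \eqref{two}--\eqref{pure},
\begin{align}
    \Av\bigl(L\,\ell(X_1)\ell(X_2)-e\,\ell(X_1)\ell(X_2)\bigr)
    &\leqq 8a_3+w(2H-2)-w(1-10w)(2H+2) \label{newh12}\\
    &=8a_3-4w+20w^2(H+1)\leqq 8a_3-\frac1{10R}. \nonumber
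\end{align}
Next, (A3) applied to \(\ell_3-\ell_1\) gives \(h_{33}\leqq 2h_{13}\).
So
\[
    \ell(y_3)\ell(X_1)\ell(X_3)\leqq 8(\ell_3+\ell_3')^2(\ell_1+\ell_1')=8(2h_{33}+4h_{13})\leqq 64a_2.
\]
With \eqref{mixed} and \eqref{pure}, this yields
\begin{align}\label{newh13}
    \Av L\,\ell(X_1)\ell(X_3)\leqq 4a_2+(2H-2)+64wa_2\leqq 8a_2+4a_3+2<8R.
\end{align}

\smallskip
\emph{Conclusion.}
Apply Lemma \ref{lem:cut} (2) to each twist.
Let \(Z_k\) be the sum of the resulting \(14\) configurations with their weights divided by \(14\).
By \eqref{newd} and \eqref{newz}, \(\tau(Z_k)\) has a negative limit, and
\[
    \lim\frac{d_c(Z_k)}{-\tau(Z_k)}=\frac{2+w}{(4+w+w\kappa_3)^2}\leqq\frac18.
\]
Then \eqref{newh12} and \eqref{newh13} give
\[
    \limsup\frac{a_3(Z_k)}{-\tau(Z_k)}\leqq a_3-\frac1{80R},\qquad\limsup\frac{a_2(Z_k)}{-\tau(Z_k)}<R.
\]
We take \(k\) large and rescale \(Z_k\) so that \(\tau=-1\).
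\end{proof}

\section{The descent}\label{sec:Descent}

Suppose that Theorem \ref{thm:sign} fails.
Rather than iterating the operations, we apply them to almost minimal configurations.
For \(0<\eta\leqq 1\), put
\[
    \Phi_\eta=d_3+h_{12}+\eta(d_2+h_{13}),\qquad F(\eta)=\inf\{\Phi_\eta(Z)\mid\tau(Z)=-1\}.
\]
Then \(0\leqq F(\eta)\leqq F(1)<\infty\).
Every configuration with \(\tau(Z)=-1\) satisfies
\begin{align}\label{AMGM}
    F(\eta)\leqq 2\sqrt{a_3(Z)}+2\eta\sqrt{a_2(Z)}\leqq\Phi_\eta(Z).
\end{align}
Indeed, for \(s_2,s_3>0\), the rescaling by \((1;(s_2s_3)^{-1},s_2,s_3)\) preserves \(z\) and turns \(\Phi_\eta\) into
\[
    s_3^2d_3+s_3^{-2}h_{12}+\eta(s_2^2d_2+s_2^{-2}h_{13}).
\]
The infimum of this is the middle term of \eqref{AMGM}.

\begin{lem}\label{lem:minimal}
For every \(\eta\) and every \(\varepsilon>0\), there is a marked curve \(\Gamma\) such that
\[
    \tau(\Gamma)=-1,\qquad a_1\leqq a_2+a_3,\qquad\Phi_\eta(\Gamma)\leqq F(\eta)+\varepsilon.
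\]
\end{lem}

\begin{proof}
Take a configuration with \(\tau=-1\) and \(\Phi_\eta<F(\eta)+\varepsilon\).
By \eqref{const}, we may discard its components with \(d_1=0\).
The rescaling by \((\lambda;1,\lambda^{-1/2},\lambda^{-1/2})\) preserves \(z\) and \(\Phi_\eta\), so we may assume that every component has \(d_1=1\).
If there are several components, replace two of them by \(\Gamma_k\) from Proposition \ref{prop:merge} with \(\Psi=\Phi_\eta\).
Restore \(\tau=-1\) by rescaling all the third markings by a common factor, which tends to \(1\).
For large \(k\), we still have \(\Phi_\eta<F(\eta)+\varepsilon\).
After finitely many steps, only one marked curve is left.

For \(\delta>0\), let \(G\) be the infimum of \(\Phi_\eta+\delta h_{23}\) over the marked curves with \(d_1=1\) and \(\tau=-1\).
By the previous paragraph, \(G+\delta/2\leqq F(\eta)+\varepsilon\) if \(\delta\) is small.
Fix such a \(\delta\), and take one of these curves \(\Gamma\) with
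\[
    \Phi_\eta(\Gamma)+\delta a_1\leqq G+\delta/2.
\]
Apply Proposition \ref{prop:merge} to two copies of \(\Gamma\) and to \(\Psi=\Phi_\eta/2+\delta h_{23}/4\).
Here \(h_{23}^+=2(a_1+a_2+a_3-1)\).
Rescale the resulting curves by \((1;1,2^{-1/2},2^{-1/2})\).
This halves \(z\) and \(\Phi_\eta\), and divides \(h_{23}\) by \(4\).
Their classes now tend to \(z(\Gamma)\).
Restoring \(\tau=-1\) as before and passing to the limit, we get
\[
    G\leqq\Phi_\eta(\Gamma)+\frac\delta2(a_1+a_2+a_3-1).
\]
The last two displayed inequalities give \(a_1\leqq a_2+a_3\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
By Lemma \ref{lem:conj}, we may keep the assumption that no two indices are conjugate.
Put
\[
    B=\frac{F(1)}2+1,\qquad\beta=\frac1{400B(B^2+1)}.
\]
Fix \(0<\eta\leqq\beta/(2B+2)\).
For \(0<\varepsilon\leqq 1\), take \(\Gamma\) as in Lemma \ref{lem:minimal}.
Put \(r=\sqrt{a_3}\), \(s=\sqrt{a_2}\) and \(R=r^2+s^2+1\).
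By \eqref{AMGM},
\begin{align}\label{almost}
    2r+2\eta s\leqq F(\eta)+\varepsilon.
\end{align}
In particular, \(r\leqq B\), and \(R\) is bounded independently of \(\varepsilon\).

Apply \eqref{AMGM} to the configuration given by Proposition \ref{prop:lower}.
We obtain
\[
    F(\eta)\leqq 2\sqrt{r^2-\frac1{100R}}+2\eta\sqrt R\leqq 2r-\frac1{100BR}+2\eta s+\frac{2\eta(B^2+1)}{\sqrt R}.
\]
Take \(\varepsilon\) so small that \(\varepsilon\leqq 1/(200BR)\) and \(\varepsilon\leqq\beta/4\).
Comparison with \eqref{almost} gives
\[
    \frac1{200BR}\leqq\frac{2\eta(B^2+1)}{\sqrt R},
\]
that is, \(\eta\sqrt R\geqq\beta\).
Since \(\sqrt R\leqq s+B+1\), it follows that \(\eta s\geqq\beta/2\).
Now apply \eqref{AMGM} to \(\Gamma\) with \(\eta/2\) in place of \(\eta\).
By \eqref{almost},
\[
    F(\eta/2)\leqq 2r+\eta s\leqq F(\eta)+\varepsilon-\eta s\leqq F(\eta)-\beta/4.
\]
This holds for all small \(\eta\), with \(\beta\) independent of \(\eta\).
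Halving \(\eta\) repeatedly contradicts \(F\geqq 0\).
\end{proof}

\part{Comparison with the Beilinson--Bloch height}\label{part:BB}

We now return to cycles.
Theorem \ref{thm:GS} follows from Theorem \ref{thm:sign} by diagonalizing the correspondences.
For Theorem \ref{thm:threefold}, we represent a given cycle by one curve, and then count the negative directions of the pairing.

\section{Review of the height pairing}\label{sec:Review}

We divide the height pairing by the degree of the field of definition.
K\"unnemann \cite{Kun} constructed it unconditionally on abelian varieties.
We use two of its standard properties \cite[\S 4]{Bei}.
\begin{enumerate}
\item[(B1)] The pairing is symmetric, and a correspondence is adjoint to its transpose. See also \cite[\S 2.1]{ZhaGS}.
\item[(B2)] Between divisors and zero-cycles, it is the N\'eron--Tate pairing of the Picard and Albanese varieties, with the sign that makes it negative definite on \(\Pic^0(C)_\bQ\) for a curve \(C\).
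\end{enumerate}
By (B1), the pairing extends uniquely, with the same properties, to the varieties whose Chow motive is a direct summand of a sum of Tate twists of motives of abelian varieties.
For the same reason, it agrees there with the pairing defined on regular models whenever the latter exists, as it does on the product of a curve and a surface \cite{ZhaCS}.

This class of varieties contains the threefolds in Theorem \ref{thm:threefold}.
Indeed, put \(\Pi=C_1\times C_2\times C_3\).
By resolution of indeterminacy, there is a generically finite surjection
\begin{align}\label{resolve}
    g\colon\wt\Pi\to X,
\end{align}
where \(\wt\Pi\) is obtained from \(\Pi\) by successively blowing up points and smooth curves.
The motive of \(X\) is a summand of that of \(\wt\Pi\).

\section{The case of Gross--Schoen cycles}\label{sec:GS}

Let \(C,J,e\) be as in the introduction.
Give \(J\) its principal polarization.
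Let \(\iota\colon C\to J\) be the map \(q\mapsto q-e\), and let \(\iota'\) be its copy on the second factor of \(C\times C\).
The correspondence \(t\in\End(J)_\bQ\), with the canonical metric of the Poincar\'e bundle, is the class \(-2(t\iota,\iota')\) for symmetric \(t\).
For example, \(-2(\iota,\iota')\) lies over \(\Delta_C-e\times C-C\times e\), where \(\Delta_C\) is the diagonal.
In this notation, \cite[Theorem 2.3.5]{ZhaGS} says that
\begin{align}\label{Zhang}
    \langle\Delta_e,(t_1\otimes t_2\otimes t_3)^*\Delta_e\rangle=-8\,(t_1\iota,\iota')(t_2\iota,\iota')(t_3\iota,\iota')\cdot(C\times C).
\end{align}

\begin{proof}[Proof of Theorem \ref{thm:GS}]
Choose one polarized representative of each isogeny class of simple abelian varieties.
Let \(t\in\End(J)_\bQ\) be positive.
The form \((t\,\cdot,\cdot)\) is pulled back from a polarization of a quotient of \(J\) isogenous to the image of \(t\).
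By Poincar\'e reducibility,
\[
    (t\iota,\iota')=\sum_k(b_k\phi_k\iota,\phi_k\iota').
\]
Here \(\phi_k\in\Hom(J,B_k)_\bQ\), each \(B_k\) is the representative of a simple factor of the image of \(t\), and \(b_k\in\End(B_k)_\bQ\) is positive.
The equality holds for the underlying bundles on \(J\times J\), and hence with the metrics by (A5).
Write \(b_k=r_k^\dagger r_k\) with \(r_k\in\End(B_k)_\bR\).
Decompose the identity of each \(B_k\) into orthogonal minimal projectors \(p\).
Then
\begin{align}\label{diag}
    (t\iota,\iota')=\sum_{k,p}P(x_{k,p},x_{k,p}'),\qquad x_{k,p}=p\,r_k\phi_k\iota.
\end{align}
Insert \eqref{diag} for \(t_1,t_2,t_3\) into \eqref{Zhang}.
The result is a sum of numbers \(8\tau(\Gamma)\), each for some choice of the data of \S\ref{sec:Set}.
They are nonnegative by Theorem \ref{thm:sign}.
\end{proof}

We also obtain a case of the inequality in \cite[Conjecture 1.4.1]{ZhaGS}.

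\begin{cor}\label{cor:AE}
Suppose that \(J\) is isogenous to the product of a CM abelian variety and an arbitrary elliptic curve \(E\).
Then \(\langle\Delta_e,\Delta_e\rangle\geqq 0\).
\end{cor}

\begin{proof}
The height is \eqref{Zhang} with \(t_1=t_2=t_3=1\), see \cite[\S 2]{ZhaGS}.
As in \eqref{diag}, write \((\iota,\iota')\) as the sum of terms \(P(x,x')\) coming from CM factors and of one term \(P(y,y')\) with \(y\in\Mor(C,E)_\bR\).
Expand \(-(\iota,\iota')^3\).
The terms that contain \(P(y,y')\) at most once are nonnegative by Theorem \ref{thm:sign}.
Lemma \ref{lem:square} gives \(\ell(y+\lambda y')^2\equiv 0\) for real \(\lambda\), so \(-P(y,y')^2\equiv\ell(y)\ell(y')/2\).
The other terms are therefore N\'eron--Tate heights, as in the proof of Lemma \ref{lem:conj}.
\end{proof}

\section{The case of threefolds}\label{sec:Three}

Let \(H\) be the divisor class on \(\Pi=C_1\times C_2\times C_3\) given by the sum of the pull-backs of one point from each factor.

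\begin{prop}\label{prop:product}
Suppose that the Jacobians of \(C_1\) and \(C_2\) have CM.
Let \(z\in\CH^2_{\hom}(\Pi)\) be orthogonal to \(H\cdot\Pic^0(\Pi)\).
Then \(\langle z,z\rangle\geqq 0\).
\end{prop}

\begin{proof}
We first write
\[
    z=r\,f_*[C]+r'H^2\qquad(r,r'\in\bQ)
\]
for a single curve \(C\) and a morphism \(f=(f_1,f_2,f_3)\colon C\to\Pi\).
Take an integral surface in a multiple of \(H\) that contains the support of a representative of \(z\).
A multiple of \(z\) is the push-forward of a Weil divisor \(D\) on the normalization of this surface.
For large \(n\), the system \(|D+nH|\) embeds the smooth locus of the normalization, so its general member is integral.
We take for \(C\) a cover of genus at least \(2\) of the normalization of that member.

Choose a point \(e\in C\) and put \(e_j=f_j(e)\).
On \(C_j\), take the Chow--K\"unneth projectors \(\pi_0,\pi_1,\pi_2\) defined by \(e_j\).
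Let \(z_{abc}\) be the image of \(z\) by \(\pi_a\otimes\pi_b\otimes\pi_c\).
By (B1), a component of type \((a,b,c)\) pairs only with those of type \((2-a,2-b,2-c)\).
If \(a+b+c\geqq 4\), then \(z_{abc}=0\).
Indeed, it lies in a group of cycles of codimension at most \(0\), or in a group of homomorphisms between two Jacobians, and these inject into cohomology.
So only the components with \(a+b+c=3\) contribute to any pairing.
They are \(z_{111}\) and
\[
    \pr_j^*b_{jk}\cdot\pr_k^*e_k\qquad(j\neq k),
\]
for some \(b_{jk}\in\Pic^0(C_j)_\bQ\).

Let \(\{j,k,l\}=\{1,2,3\}\).
For \(b\in\Pic^0(C_j)\), we have
\[
    0=\langle z,H\cdot\pr_j^*b\rangle=\langle b_{jk}+b_{jl},b\rangle.
\]
So \(b_{jl}=-b_{jk}\).
By (B2),
\[
    \langle z,z\rangle=\langle z_{111},z_{111}\rangle+2\sum_{j=1}^3\langle b_{jk},b_{jl}\rangle\geqq\langle z_{111},z_{111}\rangle.
\]

It remains to treat \(z_{111}\).
The class \(H^2\) is a sum of classes pulled back from products of two factors, so \(\pi_1^{\otimes3}\) kills it.
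The same is true of the images in \(\Pi\) of the six partial diagonals in \(\Delta_e\), since each of them has some coordinate equal to \(e_j\) and \(\pi_1\) kills \(e_j\).
Thus
\[
    z_{111}=r\,\pi_1^{\otimes3}(f_1\times f_2\times f_3)_*\Delta_e.
\]
By (B1),
\[
    \langle z_{111},z_{111}\rangle=r^2\langle\Delta_e,(t_1\otimes t_2\otimes t_3)^*\Delta_e\rangle,\qquad t_j=(f_j\times f_j)^*\pi_1.
\]
The correspondence \(t_j\) is trivial on \(e\times C\) and \(C\times e\).
It induces the positive endomorphism \(f_j^*f_{j*}\) of \(J\), whose image is a quotient of the Jacobian of \(C_j\).
So Theorem \ref{thm:GS} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threefold}]
Take \(g\) as in \eqref{resolve}.
Let \(K\) be a number field over which all our varieties, maps and classes are defined, including each center of the blow-ups.
Let \(\rho\) be the Mordell--Weil rank of \(\Pic^0(\Pi)=\Pic^0(\wt\Pi)\) over \(K\).

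Consider the classes \(y\in\CH^2_{\hom}(\Pi_K)\) such that \(Hy\) has trivial Albanese image.
They form a subspace of codimension at most \(\rho\).
The pairing is nonnegative on it by (B1), (B2) and Proposition \ref{prop:product}.
Blowing up a point does not change \(\CH^2_{\hom}\).
Blowing up a curve \(B\) adds the orthogonal summand \(\Pic^0(B)_\bQ\).
By (B1), the pairing on this summand is the negative of that on \(B\), so it is nonnegative.
Hence the pairing is nonnegative on a subspace \(W\subseteq\CH^2_{\hom}(\wt\Pi_K)\) of codimension at most \(\rho\).

By Bertini's theorem, a positive multiple of \((g^*L)^2\) is the class of a smooth curve \(D\subset\wt\Pi\).
For a nonzero holomorphic \(1\)-form \(\alpha\) on \(\wt\Pi(\bC)\), we have \(\int_Di\alpha\wedge\ol\alpha>0\).
This is because \(g^*L\) is represented by a semipositive form that is positive on an open set.
So \(\Pic^0(\wt\Pi)\to\Pic^0(D)\) has finite kernel.
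For \(b\in\Pic^0(\wt\Pi)\), the number \(\langle g^*L\cdot b,g^*L\cdot b\rangle\) is a positive multiple of \(\langle b|_D,b|_D\rangle\).
By (B2), the space \(N=g^*L\cdot\Pic^0(\wt\Pi_K)_\bQ\) has dimension \(\rho\), and the pairing is negative definite on it.

The class \(g^*z\) is orthogonal to \(N\), since \(\langle g^*z,g^*L\cdot b\rangle=\langle Lz,g_*b\rangle=0\).
Suppose that \(\langle z,z\rangle<0\).
Then \(\langle g^*z,g^*z\rangle=\deg(g)\langle z,z\rangle<0\).
So \(N+\bQ g^*z\) is negative definite of dimension \(\rho+1\).
It must meet \(W\) nontrivially, which is a contradiction.
\end{proof}

\begin{rem}
The proof only uses that \(Lz\) has trivial Albanese image.
\end{rem}

\begin{ex}\label{ex:threefolds}
A CM abelian surface is isogenous to a product of two elliptic curves or to the Jacobian of a curve of genus \(2\).
So it is dominated by a product of two curves with CM Jacobians, and so is its Kummer surface.
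The Fermat curves \(1+s^d=s'^d\) and \(1+t^d+t'^d=0\) have CM Jacobians, and their product dominates the Fermat surface by \((1:s:s't:s't')\).
Theorem \ref{thm:threefold} applies to the product of any of these surfaces with any curve.

Let \(F\) be a squarefree binary form of degree \(d\geqq 2\) over \(\ol\bQ\).
Take the above two Fermat curves and the curve \(y^d=F(u,1)\).
The map to \(\bP^4\) given by
\[
    (u:1:ys:ys't:ys't')
\]
dominates the smooth hypersurface \(F(x_0,x_1)+x_2^d+x_3^d+x_4^d=0\).
This hypersurface has trivial Albanese variety.
Hence the height pairing is positive semidefinite on the whole of its group \(\CH^2_{\hom}\).
\end{ex}

\end{document}
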